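\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\ISA}{\mathrm{SA}^{-1}}
\newcommand{\first}{\mathrm{first}}
\newcommand{\SSS}{\mathsf{S}}
\newcommand{\zero}{\mathtt{0}}
\newcommand{\zz}{\mathtt{z}}
\newcommand{\DS}[1]{\par\smallskip\noindent\emph{#1.}\ }

\title{Tight Cell-Probe Bounds for Constant-Time Suffix Array Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

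\begin{document}
\maketitle

\begin{abstract}
A suffix array query on a text $T\in[0\dd\sigma)^N$ asks where the $i$th
smallest suffix of $T$ begins. Grossi and Vitter (STOC 2000) asked whether
$\bigO(N)$ bits suffice to answer such queries on a binary text in constant
time. Kempa and Kociumaka (2026) gave a negative answer: a deterministic
constant-time index needs $\Omega(N\log^\epsilon N)$ bits, for an unspecified
$\epsilon>0$ that depends on the query time.

We determine the optimal space for every constant number $t$ of probes. For
every alphabet size $2\le\sigma\le N$, and every cell size $w$ between a
constant multiple of $\log N$ and a small power of $N$, it is
\[
  \Theta\Bigl(N\log\sigma\cdot
  \min\bigl\{(\log_\sigma N)^{1/t},\ (\log_w N)^{1/(t-1)}\bigr\}\Bigr)
\]
bits, where the second term is omitted for $t=1$. For binary texts and
logarithmic cells, this is $\Theta(N\log^{1/t}N)$. Both directions are new:
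\begin{itemize}
\item The lower bound holds for randomized indexes that answer only a
  constant fraction of the queries correctly. Its constant does not depend on
  $t$, so it also strengthens the known tradeoff for growing $t$.
\item The upper bound is a deterministic index that makes at most $t$ probes
  on every text. For growing $t$, its size is within a factor $\bigO(t)$ of
  the lower bound.
\end{itemize}
\end{abstract}

\section{Introduction}\label{sec:intro}

Sort the suffixes of a text $T\in[0\dd\sigma)^N$ and write down where each of
them begins. The resulting permutation is the \emph{suffix array}
$\SA[1\dd N]$~\cite{MM93}. The occurrences of a pattern occupy an interval of
this array, so the cost of retrieving one entry is the cost of reporting one
occurrence. A plain array returns an entry with a single memory access, but it
is larger than the text by a factor of $\log_\sigma N$.

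Compressed indexes~\cite{GV05,FM05} reduce this factor by spending more
accesses per query. Grossi and Vitter~\cite{GV05} achieved
$\bigO(N\log\sigma)$ bits with $\bigO(\log_\sigma^\epsilon N)$ query time, and
asked whether constant time is possible in this space for $\sigma=2$. Query
time $\bigO(t)$ is achievable with
$\bigO(tN\log\sigma\cdot\log_\sigma^{1/t}N)$ bits. This was shown by
Rao~\cite{Rao02} for binary texts and by Kempa and Kociumaka~\cite{KK26b} for
all alphabets.

Kempa and Kociumaka~\cite{KK26a} recently proved that a deterministic index
for binary texts with $S\ge N$ bits and $\Theta(\log N)$-bit cells has
worst-case query time
\begin{equation}\label{eq:old}
  t=\Omega\left(\frac{\log\log N}{\log((S/N)\log\log N)}\right).
\end{equation}
They derive this from the lower bound of Gr{\o}nlund and Larsen~\cite{GL16}
for the ball inheritance problem~\cite{CLP11}.

These results settle the question of Grossi and Vitter, but they do not
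determine how much space a given number of probes requires. The constants
hidden in the query times end up in an exponent, so the stated bounds place
the optimum only at $N\log^{\Theta(1/t)}N$. Moreover, \eqref{eq:old} does not
cover randomized indexes or large cells, and it gives no superconstant bound
once $\log\sigma\ge\log^{\Omega(1)}N$. This leaves the following question.

\begin{center}
\fbox{\parbox{0.8\textwidth}{\centering\textbf{Question:}
\emph{How many bits are necessary and sufficient\\ to answer suffix array
queries with $t$ probes?}}}
\end{center}

\paragraph{Our Results}
We answer this question, up to a constant factor, for every constant $t$. For
cells of $w$ bits, define
\begin{equation}\label{eq:B}
  B=\min\bigl\{(\log_\sigma N)^{1/t},\ (\log_w N)^{1/(t-1)}\bigr\},
\end{equation}
where the second term is omitted if $t=1$. The \emph{success probability} of
an index is taken over its random bits and a uniformly random query; see
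Section~\ref{sec:model}.

\begin{theorem}[Lower bound]\label{th:lower}
For every constant $\alpha\in(0,1]$, there is a constant $c>0$ with the
following property. Let $N$ be sufficiently large, $2\le\sigma\le N$,
$\log N\le w\le N^c$, and $1\le t\le\log N$. Every randomized $t$-probe suffix
array index with success probability $\alpha$ occupies
$\Omega(B\cdot N\log\sigma)$ bits. The hidden constant depends only
on~$\alpha$.
\end{theorem}

\begin{theorem}[Upper bound]\label{th:upper}
There is an absolute constant $C$ with the following property. Let $N$ be
sufficiently large, $2\le\sigma\le N$, $C\log N\le w\le N$, and $t\ge1$. There
is a deterministic $t$-probe suffix array index that occupies
$\bigO(t\cdot B\cdot N\log\sigma)$ bits. The hidden constant is absolute.
\end{theorem}

For the usual cell size, the two theorems read as follows.

\begin{corollary}\label{cor:main}
Let $C\log N\le w=\log^{\bigO(1)}N$, and consider indexes that are
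deterministic or have a constant success probability.
\begin{enumerate}
\item For every fixed $t$, the optimal size of a $t$-probe index is
  $\Theta(N\log\sigma\cdot\log_\sigma^{1/t}N)$ bits.
\item A $t$-probe index of $\rho N\log\sigma$ bits, where $\rho\ge1$, satisfies
  \[ t\ge\frac{\log\log_\sigma N}{\log\rho+\bigO(1)}. \]
\item If $\log_\sigma N\to\infty$ and $\rho=(\log\log_\sigma N)^{\omega(1)}$,
  then $\lceil(1+o(1))\log\log_\sigma N/\log\rho\rceil$ probes suffice with
  $\rho N\log\sigma$ bits.
\end{enumerate}
\end{corollary}

For a binary text, one, two, and three probes thus cost $\Theta(N\log N)$,
$\Theta(N\sqrt{\log N})$, and $\Theta(N\sqrt[3]{\log N})$ bits, respectively.
The second item strengthens \eqref{eq:old}. It has the optimal leading
constant, allows errors, measures space against the size of the text over any
alphabet, and has no $\log\log N$ factor inside the denominator. By
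\eqref{eq:B}, for fixed $t\ge2$, larger cells give no asymptotic saving until
$\log_\sigma w$ exceeds $\log_\sigma^{1/t}N$, and they do give one beyond that
threshold.

Tracking the constants in the earlier proof would not yield
Theorem~\ref{th:lower}. The reduction in~\cite{KK26a} makes additional probes,
which change the exponent, and the argument in~\cite{GL16} loses a power of
$\log\log N$ for each probe. We therefore work with suffix arrays directly.

We do not close the factor-$t$ gap between the two theorems when $t$ grows. In
particular, for $\bigO(N\log\sigma)$ bits and logarithmic cells, the optimal
query time remains between $\Omega(\log\log_\sigma N)$ and
$\bigO(\log_\sigma^\epsilon N)$. As discussed in~\cite{GL16} for ball
inheritance, a higher lower bound would have to go beyond the known techniques
for static data structures.

\paragraph{Related Work}
Our lower bound uses cell sampling~\cite{Siegel04,PTW10} and two ideas of
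Gr{\o}nlund and Larsen~\cite{GL16}: frequently probed cells can be revealed
cheaply, and two related queries that probe the same cell give a short
description of a part of the input. The new ingredients are
Lemmas~\ref{lm:separated} and~\ref{lm:exposed}, which replace their
round-by-round probe elimination, and Lemma~\ref{lm:first}. The random coloring
in Lemma~\ref{lm:separated} goes back to Hansel~\cite{Hansel64}. Forcing one
set into the sample, as in Lemma~\ref{lm:exposed}, resembles a step in the
proof of the improved sunflower lemma~\cite{ALWZ21}.

Our upper bound follows the multilevel design of~\cite{GV05,Rao02,CLP11}. It
uses string synchronizing sets~\cite{KK19} and treats periodic positions
separately, as in~\cite{KK23}. Runs are grouped by powers of two, similarly to
the range-counting structure of~\cite{KK26a}. The use of large cells is related
to the blocking in external-memory range trees~\cite{GAA03}.

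Other lower bounds for text indexes, such as those of Demaine and
L\'opez-Ortiz~\cite{DL03} and Thankachan~\cite{Tha26}, assume that the text is
stored verbatim next to the index. We make no assumption about the
representation. Inverse suffix array queries behave differently, as they can be
answered in constant time with $\bigO(N\log\sigma)$ bits~\cite{KK26b}.

\paragraph{Organization of the Paper}
Section~\ref{sec:prelim} fixes the notation and the model, and
Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:tools}
contains two combinatorial lemmas. Theorem~\ref{th:lower} is proved in
Section~\ref{sec:lower}. Theorem~\ref{th:upper} and Corollary~\ref{cor:main}
are proved in Section~\ref{sec:upper}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Definitions}

We write $[a\dd b]$ and $[a\dd b)$ for integer intervals, $T[a\dd b)$ for
substrings, and $\prec$ for the lexicographic order. The \emph{rank} of a
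position $j$ is $\ISA[j]$. Logarithms without a base are binary. Throughout,
$N$ is sufficiently large, and
\[ H=N\log\sigma,\qquad \ell=\log_\sigma N. \]

\begin{observation}\label{ob:small}
Let $a\ge1$ be a constant. If $w\le\max\{\sigma,\log N\}^a$, then
$B=\Theta(\ell^{1/t})$, with constants depending only on $a$.
\end{observation}
\begin{proof}
We may assume $t\ge2$. If $w\le\sigma^a$, then
$(\log_wN)^{1/(t-1)}\ge(\ell/a)^{1/(t-1)}\ge\ell^{1/t}/a$. If $w\le\log^aN$,
put $y=\log\log N$. The logarithm of $\ell^{1/t}/(\log_wN)^{1/(t-1)}$ is at
most
\[ \frac yt-\frac{y-\log(ay)}{t-1}=\frac{\log(ay)-y/t}{t-1}. \]
This is positive only for $t>y/\log(ay)$, and then it is
$\bigO(\log^2(ay)/y)=\bigO(1)$.
\end{proof}

\subsection{Model of Computation}\label{sec:model}

Fix $N$, $\sigma$, $w$, and $t$. An \emph{index} of size $S=sw$ represents each
text in $[0\dd\sigma)^N$ by $s\ge1$ cells of $w$ bits. Given $i\in[1\dd N]$,
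the query algorithm of a \emph{$t$-probe} index adaptively reads at most $t$
cells and returns a position. Computation and preprocessing are free. A
deterministic index always returns $\SA[i]$. In a randomized index,
preprocessing and queries share a random string, which is independent of the
text and free to read. The index has \emph{success probability $\alpha$} if,
for every text and a uniformly random $i$, it returns $\SA[i]$ with probability
at least~$\alpha$.

\subsection{Periodic Positions and String Synchronizing Sets}\label{sec:sss}

This subsection is used only for the upper bound. Fix $T\in[0\dd\sigma)^N$ and
an integer $1\le\tau\le N/2$. Position $N+1$ stands for the empty suffix. A
\emph{sorted list} is a list of distinct positions from $[1\dd N+1]$ in the
lexicographic order of their suffixes.

\begin{definition}[Contexts and classes]\label{def:classes}
The \emph{context} of a position $j$ is $T[j\dd\min\{j+3\tau-1,N+1\})$. The
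position is \emph{short} if its context has fewer than $3\tau-1$ symbols.
Otherwise, it is \emph{periodic} if the smallest period $\pi$ of its context is
at most $\tau/3$, and \emph{nonperiodic} if not.

For a periodic $j$, let $Q=T[j\dd j+\pi)$. Let $x(j)$ be the length of the
longest common prefix of $T[j\dd N]$ and $QQQ\cdots$, and let $e(j)=j+x(j)$.
The \emph{side} of $j$ records whether $T[j\dd N]\prec QQQ\cdots$.

Two positions are in the same \emph{class} if they have the same context and,
if periodic, the same side.
\end{definition}

There are at most $2\sigma^{3\tau}$ classes, and each is an interval of the
lexicographic order. Every short position forms its own class. On a periodic
class, $x$ is monotone in the lexicographic order, because all its suffixes lie
on one side of $QQQ\cdots$. Members of such a class with equal $x(j)$ are
ordered like the suffixes starting at~$e(j)$.

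\begin{theorem}[{\cite{KK19}}]\label{th:sss}
There is a set $\SSS\subseteq[1\dd N-2\tau+1]$ of size $\bigO(N/\tau)$ such
that:
\begin{enumerate}
\item For $j\le N-2\tau+1$, membership of $j$ in $\SSS$ depends only on
  $T[j\dd j+2\tau)$.
\item If $j$ is not short, then $\SSS\cap[j\dd j+\tau)\ne\emptyset$ if and only
  if $j$ is nonperiodic.
\end{enumerate}
\end{theorem}

For a nonperiodic $j$, let $\delta(j)\in[0\dd\tau)$ be the smallest integer
with $j+\delta(j)\in\SSS$. By the first property, $\delta$ is constant on each
nonperiodic class.

\begin{lemma}[{\cite{KK23}; see also~\cite[Appendix~A]{KK26a}}]\label{lm:runs}
The value $e(j)$ is constant on every maximal interval of consecutive periodic
text positions. The sum of $x(j)$ over the left endpoints $j$ of these
intervals is at most $2N$.
\end{lemma}

\section{Technical Overview}\label{sec:overview}

\paragraph{The Lower Bound}
We turn a small index into an impossibly short encoding of a random text. A
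table of negligible size translates a rank into the first $k\approx\ell$
symbols of its suffix. With $\bigO(\log(\sigma w))$ bits of advice, it also
translates these symbols back into the rank.

The encoding reveals a random fraction of about $p$ of the memory, and the
decoder runs every query until it needs a cell that was not revealed. Suppose
that the queries with answers $j<j'<j+k$ both request the same rarely used
cell, or that both finish. We call this a \emph{link}. A few bits then lead
from the first query to the second, and hence from $T[j\dd j+k)$ to
$T[j'\dd j'+k)$. The decoder learns $j'-j$ new symbols. If long links cover a
constant fraction of the text, the revealed cells must hold $\Omega(H)$ bits,
so $S=\Omega(H/p)$.

The main step is to show that links cover most of the correctly answered
positions, however the probe sequences overlap. Among any number of probe
sequences of length at most $u$, arranged on a line, the expected number not
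straddled by a link is at most $2e(2e/p)^u$. We apply this with $u=t-1$ to
queries whose first cell is revealed. A random padding of the text makes the
first cells of nearby positions distinct, so about $p\ell$ such queries are
available among $k$ consecutive positions. Links must also be long enough to
pay for their description, which limits us to about $\log N/\log(\sigma w)$
queries. The two requirements $p^{-(t-1)}\ll p\ell$ and
$p^{-(t-1)}\ll\log N/\log(\sigma w)$ give the two terms of~\eqref{eq:B}.

\paragraph{The Upper Bound}
A query moves through increasingly sparse lists of text positions, and the last
list is stored explicitly. Each move may use only one probe, so it cannot call
a rank or select structure. We choose the targets so that, along the
lexicographic order, their indices and their distances from the source change
slowly on average. Almost every group of consecutive moves then fits in one
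cell. The remaining groups are so rare that we can store their final answers.
With large cells, the first move needs to identify only the cell holding its
target, which costs $\bigO(1)$ bits per query.

\section{Tools}\label{sec:tools}

A \emph{$u$-path} is a sequence of at most $u$ distinct \emph{cells} followed
by a terminal element $\star$, which is common to all paths. For $u$-paths
$P_1,\ldots,P_m$ and $j\ne i$, let $\first(j,i)$ be the first element of $P_j$
that belongs to $P_i$. It exists because both paths contain~$\star$.

\subsection{Separated Families of Paths}

\begin{lemma}\label{lm:separated}
Let $P_1,\ldots,P_m$ be $u$-paths such that $\first(j,i)\ne\first(j',i)$
whenever $j<i<j'$. Then $m\le(2e)^{u+1}$.
\end{lemma}
\begin{proof}
Assume $m\ge1$. The proof has three steps.
\begin{enumerate}
\item Color each element red or blue, independently and uniformly. Keep an
  index $i$ if $\first(j,i)$ is red for all $j<i$ and blue for all $j>i$. By
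  assumption, these requirements concern two disjoint subsets of $P_i$, so $i$
  is kept with probability at least $2^{-(u+1)}$. Fix a coloring for which the
  set $I$ of kept indices satisfies $|I|\ge m2^{-(u+1)}$. For distinct
  $i,j\in I$,
  \begin{equation}\label{eq:color}
    \first(i,j)\text{ is red}\quad\Longleftrightarrow\quad i<j.
  \end{equation}

\item Let $z(c)$ be the number of $j\in I$ with $c\in P_j$. For $i\in I$ and
  $c\in P_i$, let $r_i(c)$ count those of these indices that satisfy $j\le i$
  if $c$ is red, and $j\ge i$ if $c$ is blue. We claim that
  \begin{equation}\label{eq:product}
    |I|\le\prod_{c\in P_i}\frac{z(c)}{r_i(c)}\qquad\text{for every }i\in I.
  \end{equation}
  Write $P_i=(c_1,\ldots,c_h)$. Let $V_a$ consist of $i$ and all $j\in I$ such
  that $P_j$ contains one of $c_1,\ldots,c_a$. Then $V_0=\{i\}$ and $V_h=I$.
  Every index $j$ counted by $r_i(c_a)$ lies in $V_{a-1}$, since otherwise
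  $\first(i,j)=c_a$ would violate~\eqref{eq:color}. Hence
  $|V_{a-1}|\ge r_i(c_a)$ and
  \[
    |V_a|\le|V_{a-1}|+z(c_a)-r_i(c_a)\le|V_{a-1}|\cdot\frac{z(c_a)}{r_i(c_a)}.
  \]
  Multiplying over $a$ proves~\eqref{eq:product}.

\item For a fixed $c$, the numbers $r_i(c)$ are $1,\ldots,z(c)$ in some order.
  Multiplying \eqref{eq:product} over $i\in I$ therefore gives
  \[
    |I|^{|I|}\le\prod_c\frac{z(c)^{z(c)}}{z(c)!}\le\prod_ce^{z(c)}
    \le e^{(u+1)|I|}.
  \]
  Thus $|I|\le e^{u+1}$, and $m\le(2e)^{u+1}$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Exposed Paths}

\begin{definition}\label{def:exposed}
Let $R$ be a set of cells. A path \emph{reaches} one of its elements under $R$
if all cells preceding that element belong to $R$. Two paths \emph{meet} if
they reach a common element. Given paths $P_1,\ldots,P_m$, an index $i$ is
\emph{exposed} if there are no $j<i<j'$ such that $P_j$ and $P_{j'}$ meet.
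\end{definition}

\begin{lemma}\label{lm:exposed}
Let $P_1,\ldots,P_m$ be $u$-paths, and let $R$ contain each cell independently
with probability $p>0$. The expected number of indices exposed under $R$ is at
most $2e(2e/p)^u$. If $p=1$, at most two indices are exposed.
\end{lemma}
\begin{proof}
If $p=1$, all paths reach $\star$, so only $1$ and $m$ can be exposed.

In general, let $D_i$ be the event that all cells of $P_i$ belong to $R$, and
let $E_i$ be the event that $i$ is exposed under $R\setminus P_i$. These events
depend on disjoint sets of cells, so they are independent. Removing cells from
$R$ cannot make two paths meet. Consequently,
\[
  \Pr[i\text{ is exposed under }R]\le\Pr[E_i]\le p^{-u}\Pr[D_i\cap E_i].
\]
It remains to show that, for every $R$, the set $I$ of indices satisfying
$D_i\cap E_i$ has size at most $(2e)^{u+1}$. Let $j<i<j'$ belong to $I$. By
$D_j$, the path $P_j$ reaches $\first(j,i)$ under $R\setminus P_i$. Likewise,
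$P_{j'}$ reaches $\first(j',i)$. By $E_i$, these two elements differ. Hence
Lemma~\ref{lm:separated} applies to the paths indexed by~$I$.
\end{proof}

\section{Cell-Probe Lower Bound for Suffix Array Queries}\label{sec:lower}

Fix $\alpha\in(0,1]$, and define the constants
\[ K=240/\alpha,\qquad A=2400K/\alpha,\qquad c=1/A. \]
Consider an index of size $S$ as in Theorem~\ref{th:lower}. Since
$BH\le N\log N$, we may assume $S\le N^2$, so an address has $\bigO(\log N)$
bits. We may also assume that every query probes at least one cell and probes
no cell twice.

For any distribution of texts, we can fix the random string of the index so
that the expected number of correctly answered queries is at least $\alpha N$.
We do this for each of the two distributions below. We will use the fact that a
prefix-free encoding of a uniformly random string in $[0\dd\sigma)^n$ has
expected length at least $n\log\sigma$.

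\subsection{Large Alphabets}

\begin{proposition}\label{pr:large-sigma}
If $\sigma>N^c$, then $S=\Omega(BH)$.
\end{proposition}
\begin{proof}
Let $T$ be uniformly random. Write down the memory, the set of correctly
answered ranks in $N$ bits, and the symbol frequencies in unary in at most $2N$
bits. The frequencies determine $T[\SA[i]]$ for every $i$, so each correct
answer determines one symbol of $T$. Append the remaining symbols as one
base-$\sigma$ number. This gives $H\le S+3N+(1-\alpha)H+1$. Since
$\log\sigma>c\log N$, we obtain $S\ge\alpha H/2$. Finally, $B\le\ell<1/c$.
\end{proof}

For the rest of this section, assume $\sigma,w\le N^c$. Note that $c<1/100$.
Denote
\[
  \lambda=\log(\sigma w),\qquad \kappa=\sigma w^4,\qquad
  k=\lfloor\log_\sigma(N/w^2)\rfloor.
\]
Then $\kappa\le N^{1/4}$ and $\ell/2\le k\le\log N\le w$.

\subsection{The Hard Distribution}

Let $g=\lfloor\ell/4\rfloor$ and $\Lambda=\lceil\sqrt N\rceil$. We have
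$N^{0.24}\le\sigma^g\le N^{1/4}$ and $\sigma^{g-2}\ge N^{0.22}$. For every
$v\in[0\dd\sigma)^g$, choose $n_v\in[1\dd\Lambda]$ independently and uniformly.
With the concatenation taken in a fixed order, define
\[
  Y=\Bigl(\bigodot_{v\in[0\dd\sigma)^g}
    (\zero^gv)^{n_v}(\zero^{2g})^{\Lambda-n_v}\Bigr)\cdot\zero^g.
\]
Thus $Y$ consists of \emph{blocks} of the form $\zero^gv$, and every block is
followed by $\zero^g$. The length of $Y$ is fixed and is
$\bigO(N^{3/4}\log N)$. The text is $T=XY$, where $X$ is an independent
uniformly random string of length $n=N-|Y|$.

\begin{observation}\label{ob:occ}
If $T[j\dd j+m)$ lies inside $X$ and $j'\ne j$, then this substring occurs at
position $j'$ of $T$ with probability at most $\sigma^{-m}$.
\end{observation}
\begin{proof}
Fix all symbols outside $[j\dd j+m)$. The equalities $T[j+a]=T[j'+a]$ determine
the remaining symbols one at a time, from right to left if $j'>j$, and from
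left to right otherwise.
\end{proof}

Let $\phi(i)$ be the first cell probed by query $i$. The function $\phi$ does
not depend on the text. The purpose of $Y$ is to prevent $\phi$ from grouping
the ranks of nearby positions.

\begin{lemma}\label{lm:first}
Let $j,j'\in[1\dd n-7g]$ be distinct. The probability that
$\phi(\ISA[j])=\phi(\ISA[j'])$ and that this cell has at most $\kappa$
preimages under $\phi$ is $\bigO(N^{-1/5})$.
\end{lemma}
\begin{proof}
Let $Z=X[j\dd j+7g)$ and $Z'=X[j'\dd j'+7g)$. Consider the following
conditions:
\begin{itemize}
\item[(i)] Neither $Z$ nor $Z'$ contains $g-1$ consecutive equal symbols.
\item[(ii)] The length-$6g$ prefixes of $Z$ and $Z'$ each occur only once
  in $X$.
\item[(iii)] The length-$g$ prefixes of $Z$ and $Z'$ differ.
\end{itemize}
By Observation~\ref{ob:occ} and a union bound, one of them fails with
probability at most
$14g\sigma^{2-g}+2N\sigma^{-6g}+\sigma^{-g}=\bigO(N^{-1/5})$. Fix an $X$
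satisfying all three, and assume by symmetry that $Z\prec Z'$. We proceed in
three steps.
\begin{enumerate}
\item We first express both ranks in terms of the numbers $n_v$. A suffix that
  starts in $X$ at a position other than $j$ has a mismatch with $Z$ inside
  $X\zero^g$. This follows from (ii) if the suffix has at least $6g$ symbols in
  $X$, and from (i) otherwise. A suffix of the final $\zero^g$ is always smaller
  than $Z$. A suffix that starts in a block $\zero^gv$ begins with $y\zero^g$,
  where $y$ is a nonempty suffix of that block. By (i), $y\zero^g$ has a
  mismatch with $Z$.

  Let $f(v)\in[0\dd2g]$ count the nonempty suffixes $y$ of $\zero^gv$ with
  $y\zero^g\succ Z$, and define $f'(v)$ likewise for $Z'$. Since
  $f(\zero^g)=f'(\zero^g)=0$, there are integers $r,r'$ depending only on $X$
  such that
  \[
    (\ISA[j],\ISA[j'])=(r,r')-\sum_vn_v\cdot(f(v),f'(v)).
  \]

\item Next, we show that the vectors $(f(v),f'(v))$ span $\mathbb{R}^2$. For
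  $v=Z'[1\dd g]$, condition (iii) gives $Z\prec v\zero^g\prec Z'$. Hence
  $f(v)>f'(v)$, and it suffices to show that $(1,1)$ lies in the span.

  Let $\zz$ be the symbol $\sigma-1$, and compare $v_1=\zz^g$ with
  $v_2=\zz^{g-1}\zero$. For each $b\in[1\dd g]$, both blocks contribute one
  string $y\zero^g$ beginning with $\zero^b\zz^{g-1}$. For each $b\in[1\dd g)$,
  both contribute one beginning with $\zz^b\zero^g$. By (i), these prefixes
  decide the comparisons with $Z$ and $Z'$. The only remaining strings are
  $\zz^g\zero^g\succ Z'$ for $v_1$ and $\zero^{g+1}\prec Z$ for $v_2$. Thus the
  vectors of $v_1$ and $v_2$ differ by $(1,1)$.

\item Choose two strings whose vectors are linearly independent, and fix $n_v$
  for all other strings. The $\Lambda^2$ remaining choices are equally likely
  and give distinct pairs $(\ISA[j],\ISA[j'])$. The first coordinate takes at
  most $4g\Lambda$ values. For each of them, at most $\kappa$ values of the
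  second coordinate cause the event in the claim. Its conditional probability
  is therefore at most $4g\kappa/\Lambda=\bigO(N^{-1/5})$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Good Positions}

Let $q=\lfloor n/k\rfloor-4$, and split $[1\dd qk]$ into $q$ \emph{windows} of
$k$ consecutive positions. Since $7g\le4k$, Lemma~\ref{lm:first} applies to
these positions. For a given text, a cell is \emph{heavy} if more than $\kappa$
of the $N$ queries probe it, and \emph{light} otherwise. The \emph{first cell}
of a position $j$ is $\phi(\ISA[j])$.

\begin{definition}\label{def:good}
A position $j$ in a window $W$ is \emph{good} if:
\begin{itemize}
\item[(a)] the query $\ISA[j]$ returns $j$;
\item[(b)] $T[j\dd j+k)$ occurs at most $\kappa$ times in $T$;
\item[(c)] at most $\kappa$ queries return a position in $W$;
\item[(d)] the first cell of $j$ is heavy or is not the first cell of any other
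  position in $W$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lm:good}
The expected number of good positions is at least $0.9\alpha N$.
\end{lemma}
\begin{proof}
In expectation, at least $\alpha N$ positions of $T$ satisfy (a). Only
$|Y|+\bigO(k)=o(N)$ positions lie outside the windows. We show that each other
condition excludes $o(N)$ positions in expectation.

By Observation~\ref{ob:occ}, the expected number of occurrences in (b) is at
most $1+N\sigma^{-k}\le2\sigma w^2$. By Markov's inequality, (b) fails with
probability at most $2/w^2$. Condition (c) fails for at most $N/\kappa$
windows, which contain at most $Nk/\kappa\le N/w^3$ positions. Finally, a light
cell has at most $\kappa$ preimages under $\phi$, so (d) fails with probability
$\bigO(kN^{-1/5})$ by Lemma~\ref{lm:first}.
\end{proof}

\subsection{Covering the Text with Links}

Set
\[
  p=\min\{1,A/B\},\qquad
  d=\bigl\lceil K\max\{\lambda/\log\sigma,\ 1/p\}\bigr\rceil.
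\]
Let $R_1$ and $R_2$ be independent of each other and of the text, and let each
contain every cell independently with probability~$p$.

\begin{definition}\label{def:link}
A good position is \emph{active} if its first cell is heavy or belongs to
$R_1$. The \emph{path} of an active position $j$ lists, in order, the light
cells that the query $\ISA[j]$ reads after its first probe, followed by
$\star$. A \emph{link} is a pair $j<j'$ of active positions in one window whose
paths meet under $R_2$. It \emph{covers} the positions $[j\dd j')$.
\end{definition}

These paths are $(t-1)$-paths. Let $U$ be the corresponding bound from
Lemma~\ref{lm:exposed}, that is, $U=2$ if $p=1$, and $U=2e(2e/p)^{t-1}$
otherwise.

\begin{lemma}\label{lm:param}
We have $Ud/k\le\alpha/10$. In particular, $d\le k$.
\end{lemma}
\begin{proof}
Let $\mu=\max\{\lambda/\log N,\ 1/(p\ell)\}$. Since $k\ge\ell/2$, we have
$d/k\le4K\mu$. It therefore suffices to prove $U\mu\le60/A$. Note that
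$\lambda/\log N=1/\ell+1/\log_wN\le2/A$. There are three cases.
\begin{itemize}
\item If $p=1$, then $U=2$ and $\mu\le2/A$.
\item If $p<1$ and $t=1$, then $U=2e$ and $p\ell=A$, so again $\mu\le2/A$.
\item If $p<1$ and $t\ge2$, then $U=2e(2e/A)^{t-1}B^{t-1}\le4e^2B^{t-1}/A$.
  Moreover, $\ell\ge B^t$ and $\log_wN\ge B^{t-1}$ give $\mu\le2/B^{t-1}$.
  Hence $U\mu\le8e^2/A<60/A$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lm:cover}
For every outcome of $(T,R_1,R_2)$, one can choose at most $2N/d$ links so that
the expected number of covered positions is at least $0.7\alpha N$.
\end{lemma}
\begin{proof}
Split each window into \emph{segments} of $d$ positions, the last possibly
shorter. Since $d\le k$, there are at most $2N/d$ segments. We discard segments
in two steps.
\begin{enumerate}
\item Discard the segments without an active position. Fix $T$. By (d), a
  segment with $m$ good positions is discarded with probability at most
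  $(1-p)^m$. Since $m(1-p)^m\le1/p$, the expected number of good positions lost
  is at most $2N/(dp)\le2N/K\le0.1\alpha N$.
\item Fix $T$ and $R_1$, and represent each remaining segment by its first
  active position. In each window, order the paths of the representatives from
  left to right, and discard the segments whose representatives are exposed
  under $R_2$. By Lemmas~\ref{lm:exposed} and~\ref{lm:param}, the expected
  number of good positions lost is at most $qUd\le0.1\alpha N$.
\end{enumerate}
By Lemma~\ref{lm:good}, the surviving segments contain at least $0.7\alpha N$
positions in expectation. Each of them is covered entirely by a link from an
earlier to a later segment of its window. In particular, it is not the last
segment, so that link covers at least $d$ positions.

Among these links, choose an inclusion-minimal family covering all surviving
segments. If three intervals share a point, one of them lies in the union of
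the other two. Hence no position is covered more than twice, and the family has
at most $2N/d$ links.
\end{proof}

\subsection{The Encoding}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
By Proposition~\ref{pr:large-sigma}, we may assume $\sigma\le N^c$. We encode
$X$ for a decoder that knows $Y$, $R_1$, and $R_2$, all of which are
independent of~$X$. Choose links as in Lemma~\ref{lm:cover}.

Call a cell \emph{known} if it is heavy or lies in $R_1\cup R_2$. Run each of
the $N$ queries until it finishes or requests a cell that is not known. Say
that the query \emph{visits} every light cell it requests in this run,
including the last request. If it finishes with an answer in a window, it also
visits that window. For a link $(j,j')$, the queries $\ISA[j]$ and $\ISA[j']$
visit a common object. This is the light cell at which their paths meet, or
their window if the paths meet at $\star$. The object has at most $\kappa$
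visitors, by the definition of a light cell or by~(c).

\DS{Encoding}
The encoding has five parts:
\begin{enumerate}
\item The contents of the cells in $R_1\cup R_2$. Their expected size is at
  most $2pS$ bits.
\item The number, addresses, and contents of the heavy cells. There are at most
  $Nt/\kappa\le N/w^3$ of them, so this takes $o(N)$ bits.
\item For every string of length $k$, the interval of ranks of the suffixes
  beginning with it. This takes $\bigO(\sigma^k\log N)=o(N)$ bits.
\item For every window, the number of chosen links in unary, and the following
  fields for each link $(j,j')$:
  \begin{itemize}
  \item the offsets of $j$ and $j'$ in the window;
  \item the index of $\ISA[j]$ in the interval of $T[j\dd j+k)$, which is at
    most $\kappa$ by (b);
  \item the index of the common object among the at most $t+1$ objects visited
    by $\ISA[j]$;
  \item the index of $\ISA[j']$ among the visitors of that object.
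  \end{itemize}
  A link costs
  $1+2\lceil\log k\rceil+2\lceil\log\kappa\rceil+\lceil\log(t+1)\rceil
  \le12\lambda$ bits. This part thus takes at most
  $q+24\lambda N/d\le o(H)+0.1\alpha H$ bits.
\item The symbols $X[a]$ for which $a-k$ is not a covered position, written as
  one base-$\sigma$ number. The expected size of this part is at most
  $(n-0.7\alpha N)\log\sigma+1$ bits.
\end{enumerate}
The length of each field is determined by what precedes it, so the encoding is
prefix-free.

\DS{Decoding}
From the first two parts, the decoder computes the visits of all queries. It
then recovers $X$ from left to right. If $a-k$ is not covered, it reads $X[a]$
from the fifth part. Otherwise, $a-k\in[j\dd j')$ for a chosen link. Since
$j+k\le a$, the string $X[j\dd j+k)$ is already known. The third and fourth
parts now give, in turn, the rank $\ISA[j]$, the common object, the rank
$\ISA[j']$, and the string $X[j'\dd j'+k)$. This string contains $X[a]$,
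because $j'<j+k\le a<j'+k$.

\DS{Analysis}
Comparing the expected length with $n\log\sigma$ gives
$2pS\ge0.6\alpha H-o(H)\ge\alpha H/2$. Since $1/p\ge B/A$, we conclude that
$S\ge\alpha BH/(4A)$.
\end{proof}

\section{Matching Data Structures}\label{sec:upper}

Our structures consist of $\bigO(t)$ arrays of fixed-length \emph{records},
each of at most $w$ bits. We pack the records so that none crosses a cell
boundary. This at most doubles the space and adds $\bigO(tw)=\bigO(tH)$ bits.
Every array is allocated at its worst-case size, so its address does not depend
on the text.

\subsection{One-Probe Jumps}

The \emph{variation} of a function $f$ along a list $j_1,\ldots,j_m$ is
$\sum_{i<m}|f(j_{i+1})-f(j_i)|$.

\begin{lemma}\label{lm:jump}
For every integer $1\le\tau\le N/2$, there are a list $L$ of $\bigO(N/\tau)$
positions and integer functions $a$ and $d$ on $[1\dd N+1]$ such that:
\begin{enumerate}
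\item $L$ is a concatenation of $\bigO(\log N)$ sorted lists;
\item $L[a(j)]=j+d(j)$ for every $j$;
\item along any sorted list, $a$ and $d$ have variation
  $\bigO(\sigma^{3\tau}N\log N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the notation of Section~\ref{sec:sss}. For each integer $y$ with
$\tau\le2^y\le N$, let
\[ E_y=\{e(j): j\text{ is periodic and }x(j)\ge2^y\}. \]
By Lemma~\ref{lm:runs}, $|E_y|\le2N/2^y$. Sort each of the sets $\{N+1\}$,
$\SSS$, and $E_y$ separately, and let $L$ be the concatenation of the results.
Then $|L|=\bigO(N/\tau)$. Define $a(j)$ and $d(j)$ as follows:
\begin{itemize}
\item If $j$ is short, then $d(j)=N+1-j$, and $a(j)$ points to the part
  $\{N+1\}$.
\item If $j$ is nonperiodic, then $d(j)=\delta(j)$, and $a(j)$ points to
  $j+\delta(j)$ in the part $\SSS$.
\item If $j$ is periodic, then $d(j)=x(j)$, and $a(j)$ points to $e(j)$ in the
  part $E_y$ with $y=\lfloor\log x(j)\rfloor$. This part exists because
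  $2^y>(3\tau-1)/2\ge\tau$.
\end{itemize}
By the triangle inequality, it suffices to bound the variation along the sorted
list of all positions. A step between two classes contributes $\bigO(N)$. On a
nonperiodic class, $d$ is constant and $a$ is increasing, so the class
contributes $\bigO(N)$.

On a periodic class, $d=x$ is monotone, so it has variation at most $N$, and
the positions with a given $y$ are consecutive. They take at most $2^y$ values
of $x$. For each value, $a$ increases within the part $E_y$. These positions
therefore contribute at most $2\cdot2^y|E_y|\le4N$ to the variation of $a$.
Moving to the next $y$ costs $\bigO(N)$. Hence each of the at most
$2\sigma^{3\tau}$ classes contributes $\bigO(N\log N)$.
\end{proof}

\begin{lemma}[Jump table]\label{lm:table}
Let $L,a,d$ be given by Lemma~\ref{lm:jump} for some $\tau\le2\ell$. Let $L'$
be a concatenation of $\bigO(\log N)$ sorted lists of total length at most $M$.
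There is a structure of
\[ \bigO\bigl(M(\tau\log\sigma+\log\log N)+N\bigr) \]
bits in which, for every index $i$ of $L'$, one record of $\bigO(\log N)$ bits
provides either the pair $(a(L'[i]),d(L'[i]))$ or the address of a record
containing $L'[i]$. The location of the first record depends only on~$i$.
\end{lemma}
\begin{proof}
Along $L'$, both functions have variation $\bigO(\sigma^{3\tau}N\log^2N)$. Let
\[
  b=\lceil3\tau\log\sigma+4\log\log N\rceil=\bigO(\log N),\qquad
  m=\lceil(\log N)/b\rceil,
\]
and split $L'$ into groups of $m$ consecutive entries. A group is
\emph{regular} if each of $a$ and $d$ has variation less than $2^b$ along it.
Only $\bigO(N/\log^2N)$ groups are irregular.

Each group has one record, which begins with a flag indicating regularity. The
record of a regular group holds the minima of $a$ and $d$ over the group and
the $2m$ differences from these minima, in $b$ bits each. The record of an
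irregular group points into a separate array that lists the positions of the
group explicitly. The group records take
$\bigO(\lceil M/m\rceil\log N)=\bigO(Mb+\log N)$ bits. Since $m\le\log N$, the
separate array takes $\bigO(N)$ bits.
\end{proof}

We choose the constant $C$ in Theorem~\ref{th:upper} so that these records fit
in $C\log N$ bits.

\subsection{Small Cells}

\begin{proposition}\label{pr:small}
If $C\log N\le w\le N$, then there is a deterministic $t$-probe index of
$\bigO(t\ell^{1/t}H)$ bits.
\end{proposition}
\begin{proof}
If $t>\log\ell$, we use only $t'=\max\{1,\lfloor\log\ell\rfloor\}$ probes,
which suffices because $\ell^{1/t'}\le4$. If $t=1$, we store $\SA$. We may thus
assume $2\le t\le\log\ell$, so that $\beta=\ell^{1/t}\ge2$.

\DS{Components}
Let $L_0=\SA$. For $h\in[1\dd t)$, let $L_h$ be the list from
Lemma~\ref{lm:jump} for $\tau=\lceil\beta^h\rceil$. We store the jump table
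from $L_{h-1}$ to $L_h$ for every $h\in[1\dd t)$, and we store $L_{t-1}$
explicitly.

\DS{Queries}
Given $i$, set $i_0=i$ and $D_0=0$. We maintain the invariant
$\SA[i]=L_h[i_h]-D_h$. For $h<t$, probe $h$ reads the record for $i_{h-1}$ in
the $h$th table. If it provides a pair $(a,d)$, we set $i_h=a$ and
$D_h=D_{h-1}+d$. Otherwise, probe $h+1\le t$ reads $L_{h-1}[i_{h-1}]$, which
determines the answer. If all tables provide pairs, probe $t$ reads
$L_{t-1}[i_{t-1}]$.

\DS{Space}
Since $|L_h|=\bigO(N/\beta^h)$, the $h$th table takes
$\bigO(\beta H+\beta^{1-h}N\log\log N)$ bits. The last list takes
$\bigO(\beta^{1-t}N\log N)=\bigO(\beta H)$ bits. The total is
$\bigO(t\beta H+N\log\log N)$. The first term dominates, because
$t\beta\ge t\log\beta=\log\ell$, and hence
$t\beta\log\sigma\ge\max\{\log\ell,\log\sigma\}\ge\frac12\log\log N$.
\end{proof}

\subsection{Large Cells}

\begin{proposition}\label{pr:large}
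If $t\ge2$ and $\max\{\sigma,\log N\}^{12}\le w\le N$, then there is a
deterministic $t$-probe index of $\bigO(t(\log_wN)^{1/(t-1)}H)$ bits.
\end{proposition}
\begin{proof}
Let $\beta=(\log_wN)^{1/(t-1)}$ and
$\tau=\lfloor\frac1{12}\log_\sigma w\rfloor\ge1$. Then
\[
  \sigma^{3\tau}\le w^{1/4},\qquad
  \tau\log\sigma\ge\tfrac12\log\log N,\qquad
  \ell/24\le\tau\beta^{t-1}\le\ell/12.
\]
Define the \emph{offset} $o(j)\in[0\dd\tau)$ of a position $j\in[1\dd N]$ to be
$0$ if $j$ is short, $\delta(j)$ if $j$ is nonperiodic, and $x(j)\bmod\tau$ if
$j$ is periodic. Call $j+o(j)$ the \emph{target} of $j$, and let $L_1$ be the
sorted list of all targets. The target of a periodic $j$ is
$e(j)-\tau\lfloor x(j)/\tau\rfloor$, so Theorem~\ref{th:sss} and
Lemma~\ref{lm:runs} give $|L_1|=\bigO(N/\tau)$. For $h\in[2\dd t)$, let $L_h$
be the list from Lemma~\ref{lm:jump} with parameter
$\lceil\tau\beta^{h-1}\rceil$.

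Split $L_1$ into \emph{pages} of $\lceil\sqrt w\rceil$ entries, and split $\SA$
into \emph{chunks} of $\lceil\log^2N\rceil$ entries. A chunk is \emph{regular}
if it lies in one class and, for each offset, the targets of its members with
that offset lie in one page. For a fixed class and offset, taking targets
preserves the lexicographic order. Each triple of a class, an offset, and a
page boundary therefore accounts for at most one irregular chunk inside a
class. Including the chunks that cross class boundaries, the number of
irregular chunks is
$\bigO(\sigma^{3\tau}\tau(1+|L_1|/\sqrt w))=\bigO(Nw^{-1/4})$.

\DS{Components}
The structure has four components.
\begin{enumerate}
\item A record of $\bigO(\log^2N)$ bits for each chunk, beginning with a flag
  indicating regularity. For a regular chunk, it holds the common context, the
  offsets of all members, and, for each offset, the index in $L_1$ of the target
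  of the first member with that offset.

  The offsets are all equal unless the class is periodic. Consider a periodic
  class with period $\pi$. If $j$ is in the class and $x(j)-\pi\ge3\tau-1$, then
  $j+\pi$ is also in the class, and $x(j+\pi)=x(j)-\pi$. The set of values of
  $x$ on the class is thus determined by its largest element in each residue
  class modulo $\pi$. We store these elements in
  $\bigO(\tau\log N)=\bigO(\log^2N)$ bits, together with the side and the value
  of $x$ at the first member. From one member to the next, $x$ stays the same or
  moves to the adjacent value in the set, in the direction given by the side.
  One more bit per member therefore determines all offsets.

\item An explicit copy of each irregular chunk, to which its record points.

\item The jump tables from $L_{h-1}$ to $L_h$ for $h\in[2\dd t)$, and the
  explicit list $L_{t-1}$.

\item A record for each page. For every entry $z$ of the page, it holds the
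  $\tau$ text symbols preceding $z$, padded if necessary. For each
  $o\in[0\dd\tau)$, it also holds a \emph{mark} telling whether $z-o$ is a
  position with offset $o$. Finally, it holds a copy of the data that the third
  component would read first for these entries. These are their records in the
  table from $L_1$ to $L_2$ if $t>2$, and the entries themselves if $t=2$. A
  page record has $\bigO(\sqrt w\log N)$ bits, so it fits in one cell.
\end{enumerate}

\DS{Queries}
Given $i$, the first probe reads the record of the chunk containing rank $i$.
If the chunk is irregular, the second probe reads $\SA[i]$. Otherwise, the
record gives the context $P$, the offset $o$ of $\SA[i]$, and the number $r$
such that $\SA[i]$ is the $r$th member of the chunk with offset $o$. It also
locates the target of the first such member. The second probe reads the record
of the page containing that target.

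Call an entry $z$ of $L_1$ \emph{eligible} if its mark for $o$ is set and it is
preceded in the text by $P[1\dd o]$. The map $z\mapsto z-o$ is an
order-preserving bijection from the eligible entries to the positions with
offset $o$ whose suffixes begin with $P[1\dd o]$. The members of our chunk with
offset $o$ are consecutive among those positions, because a chunk is an
interval of ranks. Hence the target of $\SA[i]$ is the $r$th eligible entry,
counting from the stored first target. By regularity, it lies in the page just
read.

We now know $i_1$ with $\SA[i]=L_1[i_1]-o$, and the second probe has already
supplied the next record for $i_1$. We continue as in
Proposition~\ref{pr:small}, using at most $t$ probes in total.

\DS{Space}
The first component takes $\bigO(N)$ bits, and the second takes
$\bigO(Nw^{-1/4}\log^3N)=\bigO(N)$ bits. We have
$|L_h|=\bigO(N/(\tau\beta^{h-1}))$ and $\log\log N=\bigO(\tau\log\sigma)$. Each
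jump table therefore takes $\bigO(\beta H)$ bits, and so does the explicit list
$L_{t-1}$. The page records take $\bigO(H)$ bits for the symbols and marks, and
$\bigO(\beta H)$ bits for the copies. The total is $\bigO(t\beta H)$.
\end{proof}

\subsection{Summary}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
If $t=1$ or $w<\max\{\sigma,\log N\}^{12}$, then $B=\Theta(\ell^{1/t})$ by
\eqref{eq:B} and Observation~\ref{ob:small}, and we apply
Proposition~\ref{pr:small}. Otherwise, we take the smaller of the indexes from
Propositions~\ref{pr:small} and~\ref{pr:large}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Observation~\ref{ob:small}, $B=\Theta(\ell^{1/t})$ uniformly in $t$. The
first item now follows from Theorems~\ref{th:lower} and~\ref{th:upper}. The
second is trivial if $t>\log N$. Otherwise, it follows by taking logarithms in
$\rho=\Omega(\ell^{1/t})$. For the third, let $C'$ be a sufficiently large
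constant and set
\[
  t=\left\lceil\frac{\log\ell}{\log(\rho/(C'\log\ell))}\right\rceil
   =\left\lceil(1+o(1))\frac{\log\ell}{\log\rho}\right\rceil.
\]
Then $t\le\lceil\log\ell\rceil$ and $\ell^{1/t}\le\rho/(C'\log\ell)$, so the
index from Theorem~\ref{th:upper} occupies at most $\rho H$ bits.
\end{proof}

\begin{thebibliography}{ALWZ21}

\bibitem[ALWZ21]{ALWZ21}
R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang.
Improved bounds for the sunflower lemma.
\emph{Annals of Mathematics}, 194(3), 2021.

\bibitem[CLP11]{CLP11}
T.~M.~Chan, K.~G.~Larsen, and M.~P\u{a}tra\c{s}cu.
Orthogonal range searching on the RAM, revisited.
In \emph{SoCG}, 2011.

\bibitem[DL03]{DL03}
E.~D.~Demaine and A.~L\'opez-Ortiz.
A linear lower bound on index size for text retrieval.
\emph{Journal of Algorithms}, 48(1), 2003.

\bibitem[FM05]{FM05}
P.~Ferragina and G.~Manzini.
Indexing compressed text.
\emph{Journal of the ACM}, 52(4), 2005.

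\bibitem[GAA03]{GAA03}
S.~Govindarajan, P.~K.~Agarwal, and L.~Arge.
CRB-tree: An efficient indexing scheme for range-aggregate queries.
In \emph{ICDT}, 2003.

\bibitem[GL16]{GL16}
A.~Gr{\o}nlund and K.~G.~Larsen.
Towards tight lower bounds for range reporting on the RAM.
In \emph{ICALP}, 2016. arXiv:1411.0644.

\bibitem[GV05]{GV05}
R.~Grossi and J.~S.~Vitter.
Compressed suffix arrays and suffix trees with applications to text indexing
and string matching.
\emph{SIAM Journal on Computing}, 35(2), 2005. Preliminary version in STOC 2000.

\bibitem[Han64]{Hansel64}
G.~Hansel.
Nombre minimal de contacts de fermeture n\'ecessaires pour r\'ealiser une
fonction bool\'eenne sym\'etrique de $n$ variables.
\emph{C. R. Acad. Sci. Paris}, 258, 1964.

\bibitem[KK19]{KK19}
D.~Kempa and T.~Kociumaka.
String synchronizing sets: Sublinear-time BWT construction and optimal LCE data
structure.
In \emph{STOC}, 2019.

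\bibitem[KK23]{KK23}
D.~Kempa and T.~Kociumaka.
Breaking the $\bigO(n)$-barrier in the construction of compressed suffix arrays
and suffix trees.
In \emph{SODA}, 2023.

\bibitem[KK26a]{KK26a}
D.~Kempa and T.~Kociumaka.
Cell-probe lower bounds and complexity-preserving reductions for suffix array
queries.
arXiv:2608.19172, 2026.

\bibitem[KK26b]{KK26b}
D.~Kempa and T.~Kociumaka.
Constant-time inverse suffix array queries in compact space and sublinear-time
construction of suffix array indexes.
arXiv:2608.19123, 2026.

\bibitem[MM93]{MM93}
U.~Manber and G.~Myers.
Suffix arrays: A new method for on-line string searches.
\emph{SIAM Journal on Computing}, 22(5), 1993.

\bibitem[PTW10]{PTW10}
R.~Panigrahy, K.~Talwar, and U.~Wieder.
Lower bounds on near neighbor search via metric expansion.
In \emph{FOCS}, 2010. arXiv:1005.0418.

\bibitem[Rao02]{Rao02}
S.~S.~Rao.
Time-space trade-offs for compressed suffix arrays.
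\emph{Information Processing Letters}, 82(6), 2002.

\bibitem[Sie04]{Siegel04}
A.~Siegel.
On universal classes of extremely random constant-time hash functions.
\emph{SIAM Journal on Computing}, 33(3), 2004.

\bibitem[Tha26]{Tha26}
S.~V.~Thankachan.
Compressed inverse suffix arrays.
In \emph{FOCS}, 2026. arXiv:2607.17287.

\end{thebibliography}
\end{document}
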